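\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{CORO*}{Corollary}
\newtheorem*{CONJ*}{Conjecture}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{setting}[theorem]{Setting}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title[Hyperbolic $\Z^k$-actions without rank-one factors]{On hyperbolic $\Z^k$-actions without rank-one factors: non-algebraic examples and Plante's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

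\begin{document}

\begin{abstract}
For every $k\ge2$ we construct a $C^\infty$ volume-preserving $\Z^k$-action on a closed aspherical $2k$-manifold that contains an expansive element with nonzero Lyapunov exponents. The action is mixing and all its nonzero elements have the Kolmogorov property, so it has no rank-one factor. Nevertheless it is not even measurably isomorphic to an affine Anosov action, and both measure rigidity and cocycle rigidity fail for it. The same construction shows that the Katok--Spatzier conjecture for Anosov $\Z^k$-actions implies Plante's 1972 conjecture for smooth transitive Anosov flows.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a closed connected smooth manifold. A diffeomorphism of $X$ is \textbf{Anosov} if $TX$ is the sum of two continuous invariant subbundles, one uniformly contracted and the other uniformly expanded. An action $\alpha\colon\Z^k\to\mathrm{Diff}^\infty(X)$ is an \textbf{Anosov action} if it contains such a diffeomorphism. It is \textbf{totally Anosov} if the directions of its Anosov elements are dense. The known examples with $k\ge2$ are commuting affine maps of infranilmanifolds, and actions such as products, which inherit the flexibility of a single diffeomorphism. The latter have a \textbf{rank-one factor}: a nontrivial factor on which $\Z^k$ acts through a homomorphism to $\Z$ or to $\R$. In this definition one may first pass to a finite cover and to a subgroup of finite index.

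\begin{CONJ*}[Katok--Spatzier, discrete case; see \cite{DX,SV,Vin}]
Let $k\ge2$. A $C^\infty$ action of $\Z^k$ with a transitive Anosov element and no smooth rank-one factor is, up to finite covers, smoothly conjugate to an affine action on an infranilmanifold.
\end{CONJ*}

The corresponding statement for volume-preserving actions of lattices in higher-rank simple Lie groups was recently proved by Lee and Maldonado \cite{LM}. They start from a measurable frame in which the derivative is constant up to a compact group, and then use the Anosov element to make the frame regular. For lattices the measurable step needs no hyperbolicity. Indeed, Rodriguez Hertz and Wang \cite{RHW26} showed that every ergodic volume-preserving analytic action of such a lattice is algebraic on an open set of full measure. It is natural to hope for the same division of labor for $\Z^k$, with the absence of rank-one factors in place of superrigidity. We show that this is not possible.

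\begin{CORO*}[Four-dimensional case of Theorem~\ref{thm:main}]
There are two commuting volume-preserving $C^\infty$ diffeomorphisms of a closed $4$-manifold, one of them expansive with nonzero Lyapunov exponents, that generate a mixing $\Z^2$-action which is not measurably isomorphic to any affine Anosov action.
\end{CORO*}

We call a measure-preserving action of $\Z^k$ \textbf{totally K} if every nonzero element has trivial Pinsker algebra. Affine actions are always taken with Haar measure.

\begin{theorem}\label{thm:main}
For every $k\ge2$ there are a closed connected aspherical manifold $X$ of dimension $2k$, whose fundamental group contains a nonabelian free group, and a $C^\infty$ action $\alpha$ of $\Z^k$ on $X$ preserving a smooth positive density, with the following properties.
\begin{enumerate}
\item The diffeomorphism $\alpha(1,\dots,1)$ is expansive and has no zero Lyapunov exponent for volume.
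\item The action is mixing and totally K for volume. The same holds for every lift of a finite-index subaction to a connected finite cover. In particular, $\alpha$ has no smooth, continuous or measurable rank-one factor.
\item The action is not measurably isomorphic to an affine Anosov action on an infranilmanifold.
\item The action has $2k$ one-dimensional Lyapunov distributions. None of them carries a measurable norm satisfying $\|D\alpha(a)v\|=e^{\chi(a)}\|v\|$ for a homomorphism $\chi\colon\Z^k\to\R$.
\item There is a continuum of pairwise singular invariant probability measures of full support, each of which is mixing and totally K.
\end{enumerate}
\end{theorem}

The manifold $X$ is built from $k$ copies of a pseudo-Anosov map that fixes a nonzero class in first cohomology. If an Anosov diffeomorphism with such a class is used instead, the resulting action is Anosov.

\begin{theorem}\label{thm:anosov}
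Let $f$ be a transitive $C^\infty$ Anosov diffeomorphism of a closed connected manifold $M$. Suppose that a root of unity is an eigenvalue of $f^*$ on $H^1(M;\R)$. Then for every $k\ge2$ there is a $C^\infty$ action of $\Z^k$ on a closed connected manifold such that
\begin{enumerate}
\item it has a transitive Anosov element and no continuous rank-one factor;
\item no lift of a finite-index subaction to a finite cover is topologically conjugate to an affine action on an infranilmanifold;
\item it is not totally Anosov.
\end{enumerate}
If $f$ preserves a smooth positive density, then so does the action, which is then mixing and totally K for volume.
\end{theorem}

No such $f$ is known, and it is an old problem to show that none exists. The problem underlies Plante's conjecture \cite{Pla}, which says that an Anosov flow with jointly integrable strong stable and unstable bundles is a suspension with constant return time.

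\begin{corollary}\label{cor:plante}
If the Katok--Spatzier conjecture holds for $\Z^k$ for one value of $k\ge2$, then Plante's conjecture holds for all transitive $C^\infty$ Anosov flows. If it holds for volume-preserving, mixing, totally K actions, then Plante's conjecture holds for volume-preserving $C^\infty$ Anosov flows.
\end{corollary}

We neither prove nor disprove the Katok--Spatzier conjecture: the actions of Theorem~\ref{thm:main} are only nonuniformly hyperbolic, and Theorem~\ref{thm:anosov} is conditional. Together they show that a proof must use uniform hyperbolicity already to obtain a measurable algebraic model, and that it must solve a problem about a single diffeomorphism. By Theorem~\ref{thm:anosov}(3), the latter applies even to a proof that Anosov $\Z^k$-actions are totally Anosov. This suggests separating the two issues.

\begin{question}
Does the Katok--Spatzier conjecture hold under the additional assumption that no power of the Anosov element fixes a nonzero class in the first real cohomology of a finite cover?
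\end{question}

\subsection{Motivation and history}

Three lines of work lead to the expectation that a hyperbolic $\Z^k$-action without rank-one factors is algebraic.

The first is global rigidity. On infranilmanifolds, Fisher, Kalinin and Spatzier \cite{FKS} and Rodriguez Hertz and Wang \cite{RHW14} proved smooth rigidity when the linear part has no rank-one factor. On arbitrary manifolds, the results of Kalinin and Spatzier \cite{KaSp}, Damjanovi\'c and Xu \cite{DX}, Spatzier and Vinhage \cite{SV}, and Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX} assume many Anosov elements and impose conditions on the coarse Lyapunov foliations.

The second is measure rigidity for algebraic actions, begun in this generality by Katok and Spatzier \cite{KS96}. On tori, Einsiedler and Lindenstrauss \cite{EL} showed that rank-one factors are the only obstruction to rigidity of measures of positive entropy. Negatively proportional exponents cause no difficulty there.

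The third is nonuniform measure rigidity. Kalinin, Katok and Rodriguez Hertz \cite{KKRH} proved absolute continuity of positive entropy measures for $\Z^k$-actions on $(k+1)$-manifolds with Lyapunov hyperplanes in general position. Katok and Rodriguez Hertz \cite{KRH} then showed that these actions are measurably algebraic. For $k=2$, Theorem~\ref{thm:main} shows that one dimension higher both conclusions can fail for mixing, totally K actions. The exponents in our examples come in opposite pairs.

The closest earlier construction is that of Vinhage \cite{Vin}, who disproved the conjecture for $\R^2$. He takes a product of two Anosov flows and changes the time of each by a cocycle over the other. Such time changes are studied further by Maldonado and Son \cite{MS}. We borrow the idea of letting each factor drive the clock of the next. A time change of a suspended $\Z^k$-action is in general no longer a suspension, and restricting it to $\Z^k$ leaves $k$ zero exponents. We use cocycles that come from integral cohomology classes, so that a new compact transversal exists. For a single flow this is the theory of cross sections \cite{Fri}. A skew product in which one system drives another by an integer cocycle is familiar from Kalikow's work on the $T,T^{-1}$ transformation \cite{Kal}.

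On the rank-one side, Hirsch \cite{Hir} excluded roots of unity on $H^1$ when all infinite cyclic covers have finite-dimensional rational homology. The general case would follow if every Anosov diffeomorphism lived on an infranilmanifold. See \cite[\S4.2.2]{CL} for a recent discussion of Plante's conjecture.

\subsection{Outline of proof and standing assumptions}

Let $\sim$ be an equivalence relation on a measure space. A measurable function $v$ is \textbf{saturated} for $\sim$ if there is a conull set on which $x\sim y$ implies $v(x)=v(y)$.

\begin{setting}[Standing assumptions]\label{setting}
Fix $k\ge2$. Indices $i$ are taken modulo $k$, the standard basis of $\Z^k$ is $e_1,\dots,e_k$, and $|\cdot|$ is the supremum norm.
\begin{enumerate}
\item $M$ is a closed connected manifold with a length metric $d$ inducing its topology, and $f$ is a bi-Lipschitz homeomorphism of $(M,d)$.
\item $\omega\in H^1(M;\Z)$ is a primitive class with $f^*\omega=\omega$.
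\item $\mu$ is an ergodic, nonatomic $f$-invariant probability measure of full support.
\item Lift $f$, $d$ and $\mu$ to the universal cover $\wt M$. Write $x\sim^sy$, respectively $x\sim^uy$, if $d(\wt f^nx,\wt f^ny)\to0$ exponentially as $n\to+\infty$, respectively $n\to-\infty$. We assume the \textbf{Hopf property}: a measurable function on $\wt M$ that is saturated for both relations is constant almost everywhere.
\end{enumerate}
When we say that $f$ is smooth, we do not require $d$ to come from the smooth structure.
\end{setting}

Section~\ref{sec2} collects the tools and verifies the Hopf property in the cases we need.

\textbf{Section~\ref{sec3}. The twisted product.} Let $\wh M$ be the infinite cyclic cover defined by $\omega$. We divide $\wh M^k$ by a free abelian group whose $i$th generator is a large deck translation in the $i$th coordinate and a lift of $f^{-1}$ in the next. The quotient $X$ is compact, and the lifts of $f$ in the $k$ coordinates descend to it. An element $a\in\Z^k$ advances the $i$th coordinate by a number of steps that is asymptotic to a linear function $\ell_i(a)$.

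\textbf{Section~\ref{sec4}. Mixing.} Some $\ell_i$ is nonzero in every direction. The Hopf argument then shows that a function obstructing mixing, or the Kolmogorov property, does not depend on the $i$th coordinate. Because of the twist, it is then invariant under the dynamics of the next coordinate. Going once around the cycle shows that it is constant.

\textbf{Section~\ref{sec5}. No algebraic model.} Measurable symmetries of $f$ that lift to $\wh M$ descend to $X$, and some of them are arbitrarily close to the identity. A totally K affine Anosov action has no such symmetries.

\textbf{Section~\ref{sec6}. Conclusion.} We apply the construction to pseudo-Anosov maps and to Anosov diffeomorphisms.

\section{Preliminaries}\label{sec2}

\subsection{Saturated functions}

Let $(Y,\nu)$ be a standard probability space with an equivalence relation $\sim$. The saturated functions form a closed subspace of $L^2(\nu)$, since a convergent sequence has a subsequence converging almost everywhere. The next lemma is the form of the Hopf argument used by Babillot \cite{Bab} and Coud\`ene \cite{Cou}.

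\begin{lemma}\label{lem:weak}
Let $g_n$ be automorphisms of $(Y,\nu)$ such that the operators $u\mapsto u\circ g_n$ converge weakly to $Q$. Suppose that for each $u$ in a dense subset of $L^2(\nu)$ there is a conull set on which $x\sim y$ implies $u(g_nx)-u(g_ny)\to0$. Then the closure of the range of $Q$ consists of saturated functions.
\end{lemma}

\begin{proof}
For $u$ in the dense subset, the Banach--Saks theorem gives a subsequence of $u\circ g_n$ whose averages converge to $Qu$ in $L^2$. A subsequence of the averages converges almost everywhere. Hence $Qu$ is saturated.
\end{proof}

We use the basic facts about the Pinsker algebra, which can be found in \cite{Gla}. It is the same for an automorphism and its inverse. It is independent of every factor with the Kolmogorov property. For the factor generated by a finite partition it is the tail algebra. It commutes with increasing limits of factors.

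\begin{lemma}\label{lem:pinsker}
Let $g$ be an automorphism of $(Y,\nu)$, and let $\mathcal U$ be a countable set of real functions generating the $\sigma$-algebra. Suppose that for each $u\in\mathcal U$ there is a conull set on which $x\sim y$ implies $u(g^nx)-u(g^ny)\to0$ exponentially as $n\to+\infty$. Then every function measurable for the Pinsker algebra of $g$ is saturated.
\end{lemma}

\begin{proof}
Fix $u\in\mathcal U$. For Lebesgue almost every $c$ we have $\nu\{|u-c|\le r\}=O(r)$. For such $c$, the Borel--Cantelli lemma gives $|u(g^nx)-c|>n^{-2}$ for almost every $x$ and all large $n$. So if $x\sim y$ lie in a suitable conull set, then $u(g^nx)$ and $u(g^ny)$ are eventually on the same side of $c$.

Choose increasing finite partitions $P_j$, built from such sets $\{u>c\}$, that together generate the $\sigma$-algebra. Every set in the tail algebra $\bigcap_N\bigvee_{n\ge N}g^{-n}P_j$ is saturated. These algebras increase to the Pinsker algebra.
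\end{proof}

\subsection{Pseudo-Anosov maps and their smooth models}

A pseudo-Anosov homeomorphism of a closed surface of genus at least two is expansive. It is bi-Lipschitz for its singular flat metric, in which it contracts stable leaves and expands unstable leaves by a constant factor. It has a Markov partition into flat rectangles with primitive transition matrix \cite{FLP}. Thurston \cite{Thu} constructed such maps that act trivially on first homology.

\begin{theorem}[Gerber--Katok \cite{GK}]\label{thm:GK}
Every pseudo-Anosov homeomorphism of a closed surface is topologically conjugate to a $C^\infty$ diffeomorphism that preserves a smooth positive density and is Bernoulli, with nonzero Lyapunov exponents, for this measure. Away from the singular points, the conjugacy takes the two invariant foliations to foliations with $C^1$ leaves tangent to continuous transverse line fields.
\end{theorem}

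We call this diffeomorphism a \textbf{smooth model} and its smooth measure the \textbf{area}. We equip the surface with the flat metric, transported by the conjugacy. A \textbf{Markov measure} is the image under the coding map of a stationary Markov chain that gives positive probability to exactly the allowed transitions. Markov measures are ergodic, nonatomic and fully supported, and the coding is one-to-one almost everywhere for them. Hence there is a continuum of pairwise singular Markov measures.

\subsection{The Hopf property}

\begin{lemma}\label{lem:hopf}
The Hopf property holds in each of the following cases.
\begin{enumerate}
\item $f$ is a transitive $C^\infty$ Anosov diffeomorphism, $d$ is Riemannian, and $\mu$ is the measure of maximal entropy or an invariant smooth volume.
\item $f$ is a smooth model of a pseudo-Anosov map and $\mu$ is the area.
\item $f$ is a smooth model of a pseudo-Anosov map and $\mu$ is a Markov measure.
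\end{enumerate}
\end{lemma}

\begin{proof}
Call an open subset of $\wt M$ a box if it is a product of a stable and an unstable plaque and $\mu$ is equivalent on it to a product measure. By Fubini's theorem, a function saturated for both relations is almost everywhere constant on each box. Since $\mu$ has full support, it suffices to show that boxes cover a connected conull open set.

In case (1) boxes cover $\wt M$. This is the local product structure of the measure of maximal entropy, or the absolute continuity of the two foliations.

In case (2), the local Pesin stable curve of a typical point is an arc in its stable leaf. The orbit returns to a set on which these curves have uniform size, and every compact arc of the leaf shrinks under iteration. So the whole leaf is the global Pesin stable manifold. The same holds for unstable leaves. By absolute continuity \cite{BP}, in a flat rectangle without singular points the conditional measures of area on unstable segments are equivalent to length, and the stable holonomy between two typical unstable segments preserves null sets. Thus boxes cover the complement of the singular points.

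In case (3), the interiors of the lifted Markov rectangles and of all their iterates are boxes. Let $\partial^s$ and $\partial^u$ be the unions of the stable and of the unstable sides, so that $f\partial^s\subset\partial^s$ and $f^{-1}\partial^u\subset\partial^u$. A point that is not covered projects to a point whose whole orbit lies in $\partial^s\cup\partial^u$. Only countably many orbits meet both sets. Only finitely many points have their whole orbit in $\partial^u$, because the nested sets $f^{-n}\partial^u$ consist of a bounded number of segments whose lengths tend to zero. The same holds for $\partial^s$. So boxes cover the complement of a closed countable subset of the plane $\wt M$, and this complement is connected.
\end{proof}

\subsection{Two results from ergodic theory}

\begin{theorem}[Relative weak Pinsker property, Austin \cite{Aus}]\label{thm:austin}
Let $\mathcal C$ be a factor of an ergodic automorphism of finite entropy, and let $\varepsilon>0$. Then the automorphism is the direct product of a Bernoulli shift and a factor that contains $\mathcal C$ and has entropy less than $h(\mathcal C)+\varepsilon$.
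\end{theorem}

An action by automorphisms is \textbf{virtually cyclic} if a subgroup of finite index acts by powers of one automorphism. We need the following theorem only for measures that are ergodic under every subgroup of finite index, and we state it in that case.

\begin{theorem}[Einsiedler--Lindenstrauss \cite{EL}]\label{thm:EL}
Let $\Z^k$, $k\ge2$, act by automorphisms on a torus $\mathbb T$ with no nontrivial virtually cyclic quotient torus. Let $\eta$ be an invariant probability measure that is ergodic under every subgroup of finite index. Then there are a subgroup $\Lambda$ of finite index and a closed $\Lambda$-invariant subgroup $G\subset\mathbb T$ such that $\eta$ is invariant under translation by $G$, and every element of $\Lambda$ has zero entropy for the image of $\eta$ in $\mathbb T/G$.
\end{theorem}

\section{The twisted product $X$ and its Lyapunov functionals}\label{sec3}

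\subsection{The manifold}

Assume Setting~\ref{setting}. Let $\wh M$ be the connected infinite cyclic cover defined by $\omega$, and let $T$ generate its deck group. Since $f^*\omega=\omega$, there is a lift $F$ of $f$ that commutes with $T$. Choose a continuous function $\theta\colon\wh M\to\R$ with $\theta\circ T=\theta+1$. It is proper, and $\varphi=\theta\circ F-\theta$ descends to $M$. If $S_s\varphi$ denotes the Birkhoff sum, then
\begin{equation}\label{eq:height}
\theta(T^tF^sx)-\theta(x)=t+S_s\varphi(x)\qquad(s,t\in\Z).
\end{equation}
Put $D=\max|\varphi|$ and fix an integer $m>3D$. For $n\in\Z^k$ define a homeomorphism $l_n$ of $\wh M^k$ by
\[
(l_nx)_i=T^{mn_i}F^{-n_{i-1}}x_i .
\]
These maps form a group $L\simeq\Z^k$.

\begin{proposition}\label{prop:compact}
The group $L$ acts freely, properly discontinuously and cocompactly on $\wh M^k$.
\end{proposition}

\begin{proof}
The map $\Theta(x)=(\theta(x_1),\dots,\theta(x_k))$ is proper. By \eqref{eq:height},
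\[
|\Theta(l_nx)-\Theta(x)-mn|\le D|n| .
\]
So $l_n$ changes $\Theta$ by at least $(m-D)|n|$, which gives the first two assertions. Given $x$, choose $n$ with $|\Theta(x)+mn|\le m/2$. Then $|n|\le|\Theta(x)|/m+1/2$, and therefore $|\Theta(l_nx)|\le|\Theta(x)|/3+2m/3$. Repeating this step moves $x$ into the compact set $\{|\Theta|\le2m\}$.
\end{proof}

The \textbf{twisted product} is the closed connected manifold $X=\wh M^k/L$. For $a\in\Z^k$, the map $F^a=F^{a_1}\times\dots\times F^{a_k}$ commutes with $L$ and induces a homeomorphism $\alpha(a)$ of $X$. The action $\alpha$ is faithful: $f$ has infinite order, so $F^a=l_n$ forces $n=a=0$. The $k$th power of the lift of $\mu$ descends to a finite $\alpha$-invariant measure of full support. We denote its normalization by $\nu_\mu$. If $f$ is smooth, then so are $X$ and $\alpha$. If moreover $\mu$ has a smooth positive density, then so does $\nu_\mu$.

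Write $F_i$ and $T_i$ for $F$ and $T$ acting on the $i$th coordinate alone. Since $l_{e_i}=T_i^mF_{i+1}^{-1}$,
\begin{equation}\label{eq:twist}
\text{both $F_{i+1}$ and $T_i^m$ induce $\alpha(e_{i+1})$ on $X$.}
\end{equation}

\subsection{The number of steps in each coordinate}

In this subsection we allow a different ergodic measure $\mu_i$ on each coordinate. Put $r_i=\int\varphi\,d\mu_i$. Since $|r_i|/m<1/3$, the equations
\begin{equation}\label{eq:ell}
\ell_i(a)=a_i+\frac{r_{i-1}}m\,\ell_{i-1}(a),\qquad i=1,\dots,k,
\end{equation}
define an invertible linear map $\ell=(\ell_1,\dots,\ell_k)$ of $\R^k$. Unless stated otherwise, all $\mu_i$ equal $\mu$. In that case, with $\kappa=\frac1m\int\varphi\,d\mu$,
\begin{equation}\label{eq:positive}
\ell_i(e_i)=\frac1{1-\kappa^k}>0,\qquad \ell_i(1,\dots,1)=\frac1{1-\kappa}>0 .
\end{equation}

\begin{lemma}\label{lem:steps}
Let $K\subset\wh M^k$ be a compact set that projects onto $X$, and let $x\in\wh M^k$. For each $a\in\Z^k$ choose $n$ with $l_nF^ax\in K$. Put $s_i=a_i-n_{i-1}$, so that the $i$th component of $l_nF^a$ covers $f^{s_i}$.
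\begin{enumerate}
\item We have $|s-a|\le|a|/2+C$, where $C$ is uniform for $x$ in a compact set.
\item For almost every $x$ with respect to the product of the lifts of the $\mu_i$, we have $s=\ell(a)+o(|a|)$ as $a\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:height}, the numbers $mn_i+S_{s_i}\varphi(x_i)$ are bounded independently of $a$. Hence $m|n|\le D|s|+O(1)\le D|a|+D|n|+O(1)$. This gives (1), because $|s-a|=|n|$ and $m>3D$.

For almost every $x$, the Birkhoff theorem for $f$ and $f^{-1}$, together with (1), gives $S_{s_i}\varphi(x_i)=r_is_i+o(|a|)$. Thus $n_i=-r_is_i/m+o(|a|)$. So $s$ satisfies \eqref{eq:ell} up to an error $o(|a|)$, which gives (2).
\end{proof}

\subsection{Hyperbolicity}

\begin{proposition}\label{prop:hyp}
Let $g=\alpha(1,\dots,1)$.
\begin{enumerate}
\item If $f$ is expansive, then $g$ is expansive.
\item If $f$ is an Anosov diffeomorphism, then so is $g$.
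\item Suppose that $f$ is smooth. An Oseledets distribution $E$ of $(f,\mu_i)$ with exponent $\lambda$, placed in the $i$th coordinate, descends to an invariant distribution $E_i$ on $X$ with Lyapunov functional $\lambda\ell_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $K$ as in Lemma~\ref{lem:steps} and $x\in K$. For $t\in\Z$ choose $h_t\in L\,F^{(t,\dots,t)}$ with $h_tx\in K$ and $h_0=\id$. Its $i$th component covers $f^{s_i(t)}$, where
\begin{equation}\label{eq:half}
|s_i(t)-t|\le|t|/2+C .
\end{equation}

(1) By proper discontinuity, the maps $(h_{t+1}h_t^{-1})^{\pm1}$ lie in a finite set $\mathcal E$ that does not depend on $x$ or $t$. In particular, the differences $s_i(t+1)-s_i(t)$ are uniformly bounded. Choose $\varepsilon_0$ so that the projection to $X$ is injective on $\varepsilon_0$-balls centered in $K$. Choose $\varepsilon<\varepsilon_0$ so that the elements of $\mathcal E$ send pairs of points at distance less than $\varepsilon$ to pairs at distance less than $\varepsilon_0$. Fix a metric on $X$ and choose $\delta$ so that every point within $\delta$ of the image of a point $z\in K$ has a lift within $\varepsilon$ of $z$.

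Suppose that two $g$-orbits stay $\delta$-close. Lift their initial points to $x\in K$ and to a point $y$ within $\varepsilon$ of $x$. By induction on $|t|$, the point $h_ty$ is within $\varepsilon$ of $h_tx$ for all $t$. Thus $d(F^sx_i,F^sy_i)<\varepsilon$ for every $s$ of the form $s_i(t)$. By \eqref{eq:half} these integers are unbounded in both directions, and their gaps are bounded independently of $\varepsilon$. If $\varepsilon$ is small enough, expansiveness of $f$ gives $x_i=y_i$ for all $i$.

(2) On $K$, the lift of a Riemannian metric of $X$ is uniformly comparable to the product of the lifts of a Riemannian metric of $M$. So, up to a bounded factor, $Dg^t$ changes the length of a vector in the $i$th coordinate as $Df^{s_i(t)}$ does. The sum of the $k$ stable bundles and the sum of the $k$ unstable bundles are $L$-invariant and descend to $X$. By \eqref{eq:half} they form an Anosov splitting.

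(3) By the same comparison and Lemma~\ref{lem:steps}(2), for almost every point and every nonzero $v\in E_i$,
\[
\log\|D\alpha(a)v\|=\lambda s_i+o(|a|)=\lambda\ell_i(a)+o(|a|). \qedhere
\]
\end{proof}

\section{Mixing and the Kolmogorov property}\label{sec4}

In this section we prove the following.

\begin{theorem}\label{thm:mixing}
Assume Setting~\ref{setting}. Let $X'\to X$ be a connected finite cover, let $\Lambda\subset\Z^k$ have finite index, and let $\alpha'$ be an action of $\Lambda$ on $X'$ covering $\alpha$. Then $\alpha'$ is mixing and totally K for the normalized lift $\nu'$ of $\nu_\mu$.
\end{theorem}

Let $\Pi$ be the group of all lifts to $\wt M$ of powers of $f$. Each of its elements covers a unique map $T^tF^s$ of $\wh M$. The group $\Pi^k$ acts on $\wt M^k$, which is the universal cover of $X'$. The lifts of the maps $\alpha(a)$ form the preimage in $\Pi^k$ of the group generated by all $F_i$ and $T_i^m$, which has index $m^k$. Hence the group $\Gamma'$ of all lifts of the maps $\alpha'(a)$ has finite index in $\Pi^k$.

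For $x,y\in X'$, write $x\sim^s_iy$ if they have lifts to $\wt M^k$ whose $i$th coordinates are $\sim^s$-related and whose other coordinates agree. Define $\sim^u_i$ in the same way. Call a function on $X'$ \textbf{Lipschitz} if its lift to $\wt M^k$ is locally Lipschitz. The elements of $\Pi^k$ are bi-Lipschitz, so summing a compactly supported Lipschitz function over the deck group produces such a function. By the Stone--Weierstrass theorem, Lipschitz functions are uniformly dense in $C(X')$.

\subsection{Contraction in one coordinate}

\begin{lemma}\label{lem:contract}
The following holds for $\nu'$-almost every $x$. Let $y\sim^s_ix$, let $u$ be Lipschitz, and let $c>0$. Then
\[
u(\alpha'(a)x)-u(\alpha'(a)y)\longrightarrow0
\]
exponentially in $|a|$ as $a\to\infty$ in the cone $\ell_i(a)\ge c|a|$. The same is true for $\sim^u_i$ and the cone $\ell_i(a)\le-c|a|$.
\end{lemma}

\begin{proof}
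Fix a compact set $\wt K\subset\wt M^k$ that projects onto $X'$, and related lifts $\wt x,\wt y$. Choose a lift $\gamma$ of $\alpha'(a)$ with $\gamma\wt x\in\wt K$. By Lemma~\ref{lem:steps}, its $i$th component covers $f^{s_i}$ with $s_i=\ell_i(a)+o(|a|)$. Deck transformations of $\wt M$ are isometries, so
\[
d(\gamma\wt x,\gamma\wt y)=d(\wt f^{s_i}\wt x_i,\wt f^{s_i}\wt y_i).
\]
This is exponentially small in $|a|$. The lift of $u$ is Lipschitz on a neighborhood of $\wt K$, and the lemma follows.
\end{proof}

\subsection{Passing from one coordinate to the next}

\begin{lemma}\label{lem:cycle}
If $v\in L^2(\nu')$ is saturated for both $\sim_i^s$ and $\sim_i^u$ for some $i$, then $v$ is constant.
\end{lemma}

\begin{proof}
By Fubini's theorem and the Hopf property, the lift $\wt v$ of $v$ to $\wt M^k$ does not depend on the $i$th coordinate. Let $\gamma\in\Pi^k$ be a lift of $T_i^m$ that moves only this coordinate. Then $\wt v\circ\gamma=\wt v$. Some power $\gamma^N$, $N\ge1$, lies in $\Gamma'$. By \eqref{eq:twist} and faithfulness of $\alpha$, it covers $g=\alpha'(Ne_{i+1})$. So $v\circ g=v$.

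In particular, $v$ lies in the range of every weak limit of the operators of $g^n$, and of those of $g^{-n}$. Since $\ell_{i+1}(e_{i+1})>0$ by \eqref{eq:positive}, Lemmas~\ref{lem:weak} and~\ref{lem:contract} show that $v$ is saturated for $\sim^s_{i+1}$ and for $\sim^u_{i+1}$. Repeating the argument, $\wt v$ depends on none of the coordinates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
Let $a_n\to\infty$ in $\Lambda$, and suppose that the operators of $\alpha'(a_n)$ converge weakly to $Q$. Those of $\alpha'(-a_n)$ converge to $Q^*$. Since $\ell$ is invertible, we may pass to a subsequence on which $\ell_i(a_n)/|a_n|$ has a nonzero limit for some $i$. By Lemmas~\ref{lem:weak} and~\ref{lem:contract}, the closed range of one of $Q,Q^*$ consists of $\sim_i^s$-saturated functions, and that of the other consists of $\sim_i^u$-saturated functions.

The operator $Q$ lies in the commutative von Neumann algebra generated by the action, so it is normal. Hence the two closed ranges coincide. By Lemma~\ref{lem:cycle} they consist of constants. Thus $Qu=\int u\,d\nu'$ for all $u$, which proves mixing.

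Let $a\in\Lambda$ be nonzero, and choose $i$ with $\ell_i(a)\ne0$. Apply Lemma~\ref{lem:pinsker} to $\alpha'(a)$ and to its inverse, with a countable uniformly dense set of Lipschitz functions. A function measurable for the Pinsker algebra is then saturated for both $\sim_i^s$ and $\sim_i^u$. So the Pinsker algebra is trivial, by Lemma~\ref{lem:cycle}.
\end{proof}

\begin{corollary}\label{cor:nofactor}
The action $\alpha$ has no $\nu_\mu$-measurable rank-one factor and no continuous rank-one factor.
\end{corollary}

\begin{proof}
Suppose that $\alpha'$ acts on a factor through a homomorphism $\sigma$ from $\Lambda$ to $\Z$ or $\R$. Since $k\ge2$, there are $a_n\to\infty$ with $\sigma(a_n)\to0$. Every $L^2$ function $u$ on the factor then satisfies $u\circ\alpha'(a_n)\to u$, so it is constant by mixing. Since $\nu'$ has full support, a continuous factor is also a point.
\end{proof}

\section{The absence of an algebraic model}\label{sec5}

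We keep Setting~\ref{setting} and the action $(X,\alpha,\nu_\mu)$, which is now known to be mixing and totally K.

\subsection{The derivative cocycle}

\begin{lemma}\label{lem:nocob}
There is no measurable function $w\colon\wh M\to\R$ such that, almost everywhere, $w\circ T^m=w+1$ and $w\circ F=w+c$ for a constant $c$. In particular, $\varphi$ is not cohomologous to a constant.
\end{lemma}

\begin{proof}
The function $v=\exp(\pi\sqrt{-1}\,w)$ would descend to the compact manifold $\wh M/\langle T^{2m}\rangle$, where it is an eigenfunction of $F$. Choose $n_j\to\infty$ with $v\circ F^{\pm n_j}\to v$. By Lemma~\ref{lem:weak}, applied along a subsequence, the lift of $v$ to $\wt M$ is saturated for $\sim^s$ and $\sim^u$. So $v$ is constant, which contradicts $v\circ T^m=-v$. If $\varphi=c+u\circ f-u$, then $w=(\theta-u)/m$ would be a function of the excluded kind.
\end{proof}

\begin{proposition}\label{prop:cocycle}
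Suppose that $f$ is smooth and that $E$ is an Oseledets distribution of $(f,\mu)$ with exponent $\lambda\ne0$. Then $E_i$ has no measurable norm satisfying $\|D\alpha(a)v\|=e^{\chi(a)}\|v\|$ for a homomorphism $\chi$.
\end{proposition}

\begin{proof}
Suppose that there is such a norm. By Poincar\'e recurrence, $\chi$ is the Lyapunov functional $\lambda\ell_i$. So $\chi(e_i)\ne0$ by \eqref{eq:positive}. Lift the norm to $\wh M^k$. Choose a measurable nonzero section of $E$, place it in the $i$th coordinate, and let $e^{w(x)}$ be its norm at $x$.

The maps $F_{i-1}$ and $T_{i-1}^m$ do not move the $i$th coordinate, so they preserve this section. By \eqref{eq:twist} they induce $\alpha(e_{i-1})$ and $\alpha(e_i)$. Hence
\[
w\circ F_{i-1}=w+\chi(e_{i-1}),\qquad w\circ T_{i-1}^m=w+\chi(e_i).
\]
Fix typical values of all coordinates except $x_{i-1}$, and divide by $\chi(e_i)$. The result contradicts Lemma~\ref{lem:nocob}.
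\end{proof}

\subsection{Small symmetries of the twisted product}

The \textbf{measurable centralizer} of an action is the group of measure-preserving automorphisms commuting with it, with the topology of convergence in measure. As a topological group it is an invariant of measurable isomorphism.

\begin{proposition}\label{prop:nondiscrete}
If $0<h_\mu(f)<\infty$, then the measurable centralizer of $(X,\alpha,\nu_\mu)$ is not discrete.
\end{proposition}

\begin{proof}
The integer part of $\theta$ identifies $\wh M$ measurably with $M\times\Z$. In these coordinates $T(x,t)=(x,t+1)$ and $F(x,t)=(fx,t+\psi(x))$, where $\psi$ is bounded.

Let $B\subset M$ have small measure $\beta>0$. Put $u(x)=S_{\rho(x)}\psi(x)$, where $\rho(x)=\min\{t\ge0:f^tx\in B\}$. The function $\psi_B=\psi+u\circ f-u$ vanishes off $B$. On $B$ it is the sum of $\psi$ up to the first return. By Kac's formula, $\int|\psi_B|\,d\mu\le\|\psi\|_\infty$. An integer-valued random variable with bounded first moment that is nonzero with probability at most $\beta$ has entropy $O(\beta\log(1/\beta))$. So for small $\beta$ the factor generated by $\psi_B$ has entropy less than $h_\mu(f)$. After the change of coordinate $t\mapsto t+u(x)$, we have $F(x,t)=(fx,t+\psi_B(x))$.

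By Theorem~\ref{thm:austin}, $(M,f,\mu)$ is the product of a factor on which $\psi_B$ is defined and a Bernoulli shift of positive entropy. By Ornstein's theorem \cite{Orn}, the latter is an infinite product of nontrivial Bernoulli shifts. Let $\Phi_j$ act as the shift on the $j$th of these and trivially on everything else. Then $\Phi_j\ne\id$, $\Phi_j\to\id$, and $\Phi_j$ commutes with $f$ and preserves $\psi_B$. Hence $(x,t)\mapsto(\Phi_jx,t)$ commutes with $F$ and $T$.

Let this map act on the first coordinate of $\wh M^k$. It descends to an element of the measurable centralizer of $\alpha$, and these elements converge to the identity. To see that they are nontrivial, note that an element $l_n\ne\id$ acts by a nontrivial map $T^tF^s$ on at least two coordinates, and that such a map has a null set of fixed points. So almost no point is identified by $L$ with a point that differs from it in the first coordinate only.
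\end{proof}

\subsection{The centralizer of an affine action}

As in the work of Katok, Katok and Schmidt \cite{KKS}, we study commuting transformations by applying measure rigidity to their graphs. Call a probability measure on a torus \textbf{flat} if it is the Haar measure of a coset of a closed connected subgroup. Equivalently, the modulus of its Fourier transform is the indicator function of a subgroup with torsion-free quotient. Hence a weak limit of flat measures is flat. Moreover, a flat measure close enough to $\delta_0$ is a point mass, because its Fourier coefficients at a basis of characters are nonzero.

\begin{lemma}\label{lem:flat}
Let $\Z^k$, $k\ge2$, act by automorphisms on a torus, with some element hyperbolic. Then every totally K invariant probability measure $\eta$ is flat.
\end{lemma}

\begin{proof}
Among the cosets of subtori that have positive measure, choose one, $C$, of least dimension. Two distinct images of $C$ meet in a null set, so there are finitely many images. Every subgroup of finite index is ergodic, so $\eta(C)=1$ and $C$ is invariant. The hyperbolic element has a finite nonempty set of fixed points in $C$. After passing to a subgroup of finite index and translating, we may therefore assume that $C$ is a subtorus.

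Some nonzero element acts trivially on any virtually cyclic quotient of $C$. This element is ergodic, so $\eta$ lives on one fiber of the quotient map. By minimality of $\dim C$, the quotient is trivial. Thus Theorem~\ref{thm:EL} applies to $C$. The image of $\eta$ in $C/G$ has zero entropy, so it is a point mass. By minimality again, $G=C$.
\end{proof}

\begin{proposition}\label{prop:discrete}
A totally K affine Anosov action of $\Z^k$, $k\ge2$, on an infranilmanifold has discrete measurable centralizer.
\end{proposition}

\begin{proof}
Write the infranilmanifold as $Y/H$, where $Y$ is a nilmanifold and $H$ is the finite holonomy group. A subgroup $\Lambda_0$ of finite index lifts to an action on $Y$ that commutes with $H$ and has a fixed point. We take this point as the origin, so that $\Lambda_0$ acts by automorphisms. The lower central series gives an equivariant tower
\[
Y=Y_c\to\dots\to Y_1\to Y_0=\{\mathrm{pt}\}
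\]
of principal bundles with structure tori $\mathbb T_j$. An Anosov element acts hyperbolically on each $\mathbb T_j$. The group $H$ acts faithfully on the torus $Y_1$, because an automorphism of a nilpotent Lie algebra that has finite order and is trivial on the abelianization is trivial.

Let $\Phi_n\to\id$ in the measurable centralizer. We show that $\Phi_n=\id$ for infinitely many $n$, which suffices.

\textbf{Lifting the graphs.} Lift the graph measure of $\Phi_n$ to an $H\times H$-invariant measure on $Y\times Y$. This is an extension of $Y/H$ with fibers of size $q=|H|^2$. So it has at most $q$ ergodic components under any subgroup of finite index in $\Lambda_0$. Choose a subgroup that maximizes their number, and let $\lambda_n$ be one of its components. Since $\Lambda_0$ permutes the components, $\lambda_n$ is invariant under $\Lambda_1=q!\,\Lambda_0$. By maximality, it is ergodic under every subgroup of finite index in $\Lambda_1$. It projects onto the graph measure of $\Phi_n$. Its marginals are absolutely continuous and invariant under an Anosov automorphism, so they are Haar measure.

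The measure $\lambda_n$ is totally K for $\Lambda_1$. Indeed, the Pinsker algebra of a nonzero element is independent of the factor $Y/H$. The extension is finite, so this algebra is finite. Its atoms are permuted by $\Lambda_1$, so there is only one.

\textbf{Convergence to the diagonal.} Pass to a subsequence with $\lambda_n\to\lambda$. Since $\Phi_n\to\id$, the measure $\lambda$ lives on the union of the graphs of the elements of $H$. By Lemma~\ref{lem:flat}, its image in $Y_1\times Y_1$ is a limit of flat measures, and so is flat. This image therefore lives on the graph of a single $h\in H$. Replacing $\lambda_n$ by $(\id\times h^{-1})_*\lambda_n$, we may assume that $h=\id$. A nontrivial element of $H$ has a null set of fixed points in $Y_1$. Hence $\lambda$ lives on the diagonal of $Y$.

\textbf{Induction along the tower.} Suppose that, for all large $n$, the measure $\lambda_n$ projects into the diagonal of $Y_{j-1}$. Then the two projections to $Y_j$ differ by an element of $\mathbb T_j$, which is a continuous equivariant function on the preimage of that diagonal. By Lemma~\ref{lem:flat}, the law of this element under $\lambda_n$ is flat, and it converges to $\delta_0$. So for large $n$ it is a point mass at a fixed point of $\Lambda_1$ close to $0$. There are only finitely many fixed points, so it is $\delta_0$. Thus $\lambda_n$ projects into the diagonal of $Y_j$.

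For $j=c$ we conclude that $\lambda_n$ lives on the diagonal of $Y$ for large $n$ in the subsequence, that is, $\Phi_n=\id$.
\end{proof}

\section{Pseudo-Anosov maps, Anosov diffeomorphisms, and Plante's conjecture}\label{sec6}

\subsection{Twisted products of pseudo-Anosov maps}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M$ be a closed orientable surface of genus at least two. Let $f$ be a smooth model of a pseudo-Anosov map that acts trivially on first homology, let $\omega$ be any primitive class, and let $\mu$ be the area. By Theorem~\ref{thm:GK} and Lemma~\ref{lem:hopf}, Setting~\ref{setting} holds. The twisted product is a smooth volume-preserving action on a closed $2k$-manifold $X$. The universal cover of $X$ is $\wt M^k\simeq\R^{2k}$, and $\pi_1(X)$ contains the nonabelian free group $\pi_1(\wh M)$.

Let $\pm\lambda$ be the Lyapunov exponents of $f$. By Proposition~\ref{prop:hyp}, the Lyapunov functionals of $\alpha$ are the $2k$ distinct functionals $\pm\lambda\ell_i$. That proposition and \eqref{eq:positive} give (1). Theorem~\ref{thm:mixing} and Corollary~\ref{cor:nofactor} give (2).

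An affine Anosov action isomorphic to $\alpha$ would be totally K. Its measurable centralizer would be discrete by Proposition~\ref{prop:discrete}. This contradicts Proposition~\ref{prop:nondiscrete} and proves (3). Proposition~\ref{prop:cocycle} gives (4).

The action $\alpha$ does not depend on the choice of $\mu$. By Lemma~\ref{lem:hopf}, Theorem~\ref{thm:mixing} also applies to every Markov measure of $f$. Mutually singular measures $\mu$ give mutually singular measures $\nu_\mu$. This proves (5).
\end{proof}

\subsection{Twisted products of Anosov diffeomorphisms}

\begin{proof}[Proof of Theorem~\ref{thm:anosov}]
A transitive Anosov diffeomorphism of a connected manifold is mixing. So we may replace $f$ by a power that fixes a primitive class $\omega\in H^1(M;\Z)$. Let $\mu$ be the invariant smooth volume if there is one, and the measure of maximal entropy otherwise. By Lemma~\ref{lem:hopf}, Setting~\ref{setting} holds. Form the twisted product with $\theta$ smooth.

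By Proposition~\ref{prop:hyp}, $g=\alpha(1,\dots,1)$ is Anosov. By Theorem~\ref{thm:mixing} it is mixing for a measure of full support, hence transitive. That theorem and Corollary~\ref{cor:nofactor} give (1) and the last assertion.

The lift $F^{(1,\dots,1)}$ of $g$ commutes with the deck group $L\simeq\Z^k$ of the connected cover $\wh M^k\to X$. So $g$ fixes a nonzero class in $H^1(X;\R)$. The pullback of this class to a finite cover is nonzero, and it is fixed by every lift of a power of $g$. On the other hand, an affine map of an infranilmanifold that is conjugate to an Anosov diffeomorphism is expansive, so its linear part is hyperbolic. It then acts hyperbolically on the first cohomology of the covering nilmanifold, which is dual to the abelianized Lie algebra. This proves (2).

By Lemma~\ref{lem:nocob}, the smooth function $\varphi$ is not cohomologous to a constant. So the pressure of $t\varphi$ is a differentiable, strictly convex function of $t$, and the means of $\varphi$ for the corresponding equilibrium states fill an open interval $I$ \cite{Rue}. Keep $\mu_1=\dots=\mu_{k-1}=\mu$, and let $\mu_k$ be an equilibrium state with mean $r_k\in I$. By \eqref{eq:ell}, the equation $\ell_1(a)=0$ reads
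\[
a_1=-\frac{r_k}m\,b(a_2,\dots,a_k),\qquad b(a_2,\dots,a_k)=a_k+\kappa a_{k-1}+\dots+\kappa^{k-2}a_2 .
\]
As $r_k$ ranges over $I$, these hyperplanes cover a nonempty open cone. By Proposition~\ref{prop:hyp}(3), every integer point of this cone acts with a zero Lyapunov exponent for some invariant measure. So it is not Anosov, which proves (3).
\end{proof}

\subsection{Jointly integrable Anosov flows}

The passage from flows to first cohomology goes back to Plante \cite{Pla}. We include it for completeness.

\begin{proof}[Proof of Corollary~\ref{cor:plante}]
Consider a transitive $C^\infty$ Anosov flow on a closed connected manifold $N$ whose strong bundles are jointly integrable. Let $\xi$ be the one-form that vanishes on the strong bundles and equals $1$ on the generator of the flow. It is closed and smooth \cite{Pla}, \cite[Lemma~4.2.7]{CL}. Its class is nonzero, since it has no zeros.

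Suppose that $b_1(N)\ge2$. Approximate $\xi$ by a closed form that has rational class and is still positive on the generator. This form defines a fibration over the circle with a connected fiber $M$, which is a global cross section. The return map $f$ is a transitive $C^\infty$ Anosov diffeomorphism, and it preserves a smooth positive density if the flow does. The Wang sequence gives
\[
b_1(N)=1+\dim\ker\bigl(f^*-\id\colon H^1(M;\R)\to H^1(M;\R)\bigr).
\]
So $1$ is an eigenvalue of $f^*$, and Theorem~\ref{thm:anosov} contradicts the assumed case of the Katok--Spatzier conjecture.

Therefore $b_1(N)=1$, and the periods of $\xi$ form a group $c\Z$ with $c>0$. A primitive of $\xi$ is a fibration $N\to\R/c\Z$ that takes the flow to the unit speed rotation. Its fibers are cross sections with constant return time $c$.
\end{proof}

\end{document}
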